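# Optimal transport maps and the minimizing Sard conjecture for analytic sub-Riemannian manifolds of rank two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Brenier–McCann theorem and the minimizing Sard conjecture on every complete real-analytic sub-Riemannian manifold of rank two. There is no restriction on the dimension, the step or the abnormal geodesics. In particular, both hold in every Carnot group of rank two.

## 1. Introduction

Throughout, $M$ is a connected real-analytic $n$-manifold. It carries an analytic bracket-generating distribution $\mathcal D$ of rank two with an analytic metric, whose Carnot–Carathéodory distance $d$ is complete.

**Theorem A.** Let $\mu,\nu$ be probability measures on $M$ with finite second moments, with $\mu$ absolutely continuous. The optimal plan for the cost $d^2$ is unique and is induced by a map $\mathsf T$. For $\mu$-almost every $x$, exactly one minimizing geodesic joins $x$ to $\mathsf T(x)$, and it is normal.

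**Theorem B.** For every $y\in M$, the endpoints of singular minimizing geodesics from $y$ form a null set. The function $d(y,\cdot)$ is analytic on an open set of full measure.

Both follow from one statement.

**Theorem C.** Let $K\subset M$ be compact and nonempty, and let $g\in C(K)$. For almost every $x$, the problem
$$\mathcal V(x)=\min\Big\{g(\gamma(-1))+\tfrac12\int_{-1}^0|\dot\gamma|^2:\ \gamma\text{ horizontal},\ \gamma(-1)\in K,\ \gamma(0)=x\Big\}$$
has exactly one minimizer, and this minimizer is a normal geodesic.

### Previous results

Ambrosio and Rigot [AR] proved existence and uniqueness of optimal maps in the Heisenberg groups. Agrachev–Lee [AL] and Figalli–Rifford [FR] extended this under Lipschitz or semiconcavity assumptions on $d^2$, which abnormal minimizers can destroy. Badreddine [Ba] treated analytic rank-two structures in dimension four. The general higher-step problem is recorded as open in [HZ]. The measure contraction property, which underlies another approach, already fails in the Engel group [BR].

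The minimizing Sard conjecture is the first assertion of Theorem B. In general the set in question was only known to be closed and nowhere dense [RT, Ag]. Rifford [Ri] proved the conjecture when minimizers have Goh-rank at most one. In rank two, Sard properties were also known in dimension three (see [BFPR]), in Carnot groups of low step (see [BV]), and in metabelian groups [L+].

The Sard conjecture for all singular curves is false for smooth rank-two distributions [LRT, WZ]. Minimizers of analytic structures can be nonsmooth [C+] and can branch [RSS].

Pass, Pinamonti and Vedovato [PPV] studied barycentric multi-marginal transport in the Heisenberg group and asked about more general Carnot groups. Lin [Li] treated structures without nontrivial abnormal minimizers. Theorem C gives the following.

**Corollary D.** Let $\mu_1,\dots,\mu_m$ be compactly supported probability measures on $M$, with $\mu_1$ absolutely continuous. Their Wasserstein barycenter is unique. Under an optimal plan for the cost $\min_y\sum_i d^2(x_i,y)$, the minimizing $y$ is almost surely unique and is a function of $x_1$. Consequently the Monge theorem of [PPV], under its hypothesis that the barycenter map is injective, holds on $M$.

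### Deduction from Theorem C

*Theorem A.* The restriction of an optimal plan to a product of compact sets is optimal between its marginals. By Kantorovich duality it is concentrated on $\{\mathcal V(x)=g(y)+d^2(x,y)/2\}$ for some continuous $g$. By Theorem C it lies on a graph, and the geodesics are unique and normal. Exhausting $M$ by compact sets shows that every optimal plan lies on a graph. Averaging two optimal plans gives uniqueness.

*Theorem B.* Take $K=\{y\}$. Almost every $x$ is reached by a unique minimizer, which is normal. By Sard's theorem, almost every $x$ is also a regular value of $\exp_y$, so this minimizer is nonsingular. Minimizers to nearby points are then normal with nearby covectors. The inverse function theorem gives analyticity near $x$.

*Corollary D.* Theorem A makes $W_2^2(\mu_1,\cdot)$ strictly convex, which gives uniqueness of the Wasserstein barycenter. As in [PPV], the first multi-marginal dual potential has the form $2\mathcal V$. Every barycenter of an optimal tuple is the initial point of a minimizer ending at $x_1$, so Theorem C applies. ∎

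### Plan of the proof

Suppose Theorem C fails on a set of positive measure. We consider all blow-ups in which that set has density tending to one, and choose one with the largest number $k$ of linear coordinates (§3). We evolve the value function for a further short time. At each contact point of this evolution, we stop at the first scale where a quadratic bound fails. A covering argument produces a new blow-up at such a scale (§5). Maximality of $k$ forces its normal controls to be polynomials. A Liouville theorem (§4) then shows that the quadratic bound did not fail.

Touching from below to produce normal geodesics is an idea of [RT, Ag]. The contact set is used as in Alexandrov–Bakelman–Pucci estimates. The rescaling comes from [NSW, St], and the use of Noetherianity is modelled on Bautin's argument.

## 2. Control systems

### Reduction to a frame

After passing to a double cover, $\mathcal D$ is oriented. Embed $M$ analytically in a Euclidean space (Grauert–Morrey). Given two minimizers, the union of the spaces $\mathcal D_z^\perp$ along them is Lebesgue null. Projecting a vector outside this union to $\mathcal D$ gives an analytic section that vanishes on neither curve. So there are countably many open sets $O$, each with an analytic orthonormal frame $F=(F_1,F_2)$, such that any two minimizers lie in one of them.

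Fix such an $O$. Call $x\in O$ **good** if at most one minimizer ending at $x$ lies in $O$, and that minimizer, if it exists, is normal. The good set is Borel, because the minimizers in $O$ form a $\sigma$-compact set of curves, as do the normal ones among them. It suffices to prove that almost every point of $O$ is good.

### Systems

A *system* on a pointed manifold $(U,o)$ consists of smooth time-dependent vector fields $X=(X_1,X_2)$ and functions $\beta=(\beta_1,\beta_2)$ with $\beta(t,o)=0$. A trajectory with control $v\in L^2$, and its action, are given by
$$\dot z=v\cdot X(t,z),\qquad \mathcal A=\int\big(\tfrac12|v|^2+\beta(t,z)\cdot v\big)\,dt .$$
For $(x,p)\in T^*U$, follow the Hamiltonian $\frac12\sum_j(p(X_j)-\beta_j)^2$ from $(x,p)$ at time $0$. The functions $w_j=p(X_j)-\beta_j$ along this solution form the *normal control* $w^{x,p}$.

Let $\phi$ be lower semicontinuous. Primes below refer to a competing trajectory.

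- A pair $(x,p)$ is *touching* if $\phi-\chi$ has a finite local minimum at $x$ for some smooth $\chi$ with $d\chi(x)=p$.
- A *support at $x$* is a trajectory on $[-\sigma,0]$ ending at $x$ such that $\phi(x')-\mathcal A'\le\phi(x)-\mathcal A$ for every trajectory with the same initial point and final point $x'$.
- A *continuation at $x$* is a trajectory on $[0,\sigma]$ starting at $x$ such that $\phi(x')+\mathcal A'\ge\phi(x)+\mathcal A$ for competitors with the same final point and initial point $x'$.

If $(x,p)$ is touching, a support at $x$ locally minimizes $\mathcal A'-\chi(x')$. Hence **its control is $w^{x,p}$**.

Compare a support or continuation with the trajectory that rests at $z(t)$ on the interval $I_t$ between $0$ and $t$. This gives
$$\tfrac12\int_{I_t}|v|^2\le\pm\big(\phi(x)-\phi(z(t))\big)+\int_{I_t}|\beta||v|,\tag{1}$$
with the plus sign for supports.

**Lemma 1.** Let $D\ge0$ be continuous, with $\{D\le\rho_1\}$ compact. On this set, and for times in a compact interval $J\ni0$, suppose that
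$$\big|\tfrac{d}{dt}D(z)\big|\le L|v|\ \text{ along trajectories},\qquad |\beta|\le L(D+\rho),\qquad|\phi|\le L(D+\rho)^2 .$$
There is $C=C(L,|J|)$ with the following property. If $C\rho<\rho_1$, then every support or continuation at a point of $\{D\le\rho\}$ satisfies $\|v\|_{L^2}\le C\rho$ and $D(z(t))\le C\rho$ on $J$.

*Proof.* Put $\ell(t)=\rho+\int_{I_t}|v|$. Until the trajectory leaves $\{D\le\rho_1\}$, we have $D(z(t))\le C\ell(t)$, and (1) gives $\int_{I_t}|v|^2\le C\ell(t)^2$. By Cauchy–Schwarz, $\ell$ at most doubles on each interval of length $1/(4C)$. ∎

Call a trajectory *regular* if the endpoint map is a submersion at its control.

**Lemma 2.** Suppose that at each time the fields $\partial_t^mX_j$ are bracket generating. On any interval there are regular trajectories with arbitrarily small control and prescribed initial, or final, point.

If systems converge smoothly, a regular trajectory of the limit is a limit, strongly in the control, of trajectories with any prescribed endpoints converging to its own.

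*Proof.* Let the interval be $[t_0,t_2]$. Among controls of norm less than $\eta$ on intervals $[t_0,t_1]$ with $t_1<t_2$, choose one maximizing the rank of the endpoint map. The endpoints of nearby controls contain a submanifold of that dimension. Extend these controls by zero. Maximality shows that the fields $X_j(t)$, for $t_1<t<t_2$, are tangent to this submanifold. So are their time derivatives and brackets, and therefore the rank is $n$.

Time reversal treats a prescribed final point. The last assertion is the implicit function theorem. ∎

### Views

Take $T,\varepsilon>0$, a smooth $\mathbb R^2$-valued function $b(t)$, an embedding $\Psi$ of an $n$-manifold into $O$, and a smooth function $\theta$ on its domain. Let $\Phi_t$ be the flow of $b(t)\cdot F$, with $\Phi_0=\mathrm{id}$. Put
$$a=b/\varepsilon,\qquad X_j(t)=\varepsilon\,\Psi^*\Phi_t^*F_j,\qquad\beta_j=a_j-X_j\theta,\qquad\phi=T\varepsilon^{-2}\,\mathcal V\circ\Psi-\theta .$$
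We call this a *view* if $\beta(t,o)=0$ and $\phi(o)=0$. The first condition implies that the central curve $\Phi_t\Psi(o)$ is a normal geodesic.

A trajectory $z$ corresponds to the horizontal curve $\gamma(Tt)=\Phi_t\Psi(z(t))$. Expanding its energy $\frac1{2T}\int|b+\varepsilon v|^2$ shows that **each minimizer ending at $\Psi(x)$ gives a support at $x$**, for as long as it remains in the domain. We also have
$$\partial_tX_1=-a_2[X_1,X_2],\qquad\partial_tX_2=a_1[X_1,X_2].\tag{2}$$

Besides changes of coordinates, two operations produce new views.

**Recentering at $(x,p)$.** Work in coordinates and let $w=w^{x,p}$. Replace $b$ by $b+\varepsilon w$, replace $\theta$ by $\theta+\phi(x)+p\cdot(z-x)$, and take $x$ as base point.

Let $P_t$ be the flow of $w\cdot X$. Let $S_t(z)$ be $p\cdot z$ plus the action of the control $w$ from $z$ between times $0$ and $t$. The new system is
$$X_j^{x,p}(t)=P_t^*X_j(t),\qquad\beta_j^{x,p}=w_j+\beta_j\circ P_t-X_j^{x,p}S_t .$$
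Hamilton's equations give $P_t^*p(t)=dS_t(x)$, so $\beta^{x,p}(t,x)=0$. A control $v$ becomes $v-w$. These formulas make sense for any system and are continuous under smooth convergence. Moreover,
$$\partial_t^mX_j^{x,p}(0)=\big(\partial_t+\operatorname{ad}(w\cdot X)\big)^mX_j\big|_{t=0}.\tag{3}$$
Thus the time derivatives at $0$ generate the same Lie algebra as before.

**Rescaling by $(\tau,\rho)$.** Replace $(T,\varepsilon,b,\theta)$ by $(\tau T,\ \rho\varepsilon,\ \tau b(\tau\,\cdot),\ \tau\rho^{-2}\theta)$. Then $X,\beta,\phi$ and controls $v$ become
$$\rho X(\tau t),\qquad\frac\tau\rho\beta(\tau t),\qquad\frac\tau{\rho^2}\phi,\qquad\frac\tau\rho v(\tau t).$$

Both operations preserve supports and continuations.

## 3. Blow-ups

Recall that $\phi_i$ *$\Gamma$-converges* to $\phi$ if $\liminf\phi_i(x_i)\ge\phi(x)$ whenever $x_i\to x$, and each $x$ has a *recovery sequence* $x_i\to x$ with $\phi_i(x_i)\to\phi(x)$. Every sequence has a $\Gamma$-convergent subsequence. We pass to subsequences freely.

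A **configuration** is a sequence of views on domains exhausting $(U,o)$, with a common time interval $[-\sigma,\sigma]$, satisfying the following conditions.

- **(C1)** The systems converge in $C^\infty_{\rm loc}$ to $(X,\beta)$, and the fields $\partial_t^mX_j(0)$ are bracket generating.
- **(C2)** The $\phi_i$ are locally uniformly bounded below and $\Gamma$-converge to $\phi$.
- **(C3)** In each compact set, the measure of $\mathcal G_i=\Psi_i^{-1}(\text{good points})$ tends to $0$.
- **(C4)** We have $T_i,\varepsilon_i\to0$, and $\Psi_i$ converges in $C^\infty_{\rm loc}$ to a constant $x_0\in O$. Also $b_i(t)=b(t,\omega_i)$, where $b$ is one analytic function and the finite-dimensional parameters $\omega_i$ converge within its domain.
- **(C5)** Uniformly in $t$, $|a_i|\to\infty$ and $|\dot a_i|\le C|a_i|$.

Lemmas 3 and 4 use only (C1), (C2) and (C4).

**Lemma 3.** Let $x_i\to x$, with $\phi_i(x_i)$ bounded.

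(a) On a short interval, depending only on the bounds, the supports at $x_i$ stay in a prescribed neighborhood of $x$ and have controls bounded in $L^2$.

(b) Suppose $x_i$ is a recovery sequence. If supports at $x_i$ on some interval stay in a compact set and have controls bounded in $L^2$, a subsequence converges strongly to a support of $\phi$ at $x$.

*Proof.* Part (a) follows from (1), the lower bound in (C2), and Cauchy–Schwarz.

For (b), let $v_i\rightharpoonup v$. The trajectories converge uniformly, and the terms $\int\beta_i\cdot v_i$ converge. For each competing control $v'$, the support inequalities give
$$\phi(x')\le\phi(x)+\mathcal A(v')-\limsup\mathcal A_i(v_i).$$
By lower semicontinuity of the action, $v$ is a support. Taking $v'=v$ shows that the norms converge. ∎

**Lemma 4.** Fix $(x_*,p_*)\in T^*U$. Take $(x,p)$ near this pair, $i$ large and $|t|$ small. Then $w_i^{x,p}(t)$ is one analytic function of $t$ and of finitely many parameters, which converge as $i\to\infty$ and $(x,p)\to(x_*,p_*)$. Moreover, there is $N$ such that the fields of all these recentered views satisfy
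$$X_j(t,z)=\sum_{m<N}\Big(\frac{t^m}{m!}+t^Nc_{jm}(t,z)\Big)\partial_t^mX_j(0,z)\tag{4}$$
near $x_*$, with coefficients $c_{jm}$ uniformly bounded in $C^\infty$.

*Proof.* In a given view, put $\hat X_j=X_j+\beta_j\partial_s$ on $U\times\mathbb R$. For a field $Y$ independent of $s$, put $h_Y=(p(t)-ds)(Y)$ along the Hamiltonian solution. Then
$$w_j=h_{\hat X_j},\qquad\dot h_Y=h_{\partial_tY}+\sum_jw_j\,h_{[\hat X_j,Y]}.$$
The embedding $(z,s)\mapsto(\Psi(z),\varepsilon^2(s+\theta(z)))$ carries $\hat X_j$ to $\varepsilon(\Phi_t^*F_j+b_j\partial_s)$. These fields are analytic in $t$, the point of $M$, $\omega$ and $\varepsilon$.

The ring of analytic germs in these variables, at their limiting values, is Noetherian. So finitely many iterated brackets and time derivatives $Y_1,\dots,Y_r$, including the $\hat X_j$, generate the module of all of them. The position in $M$ and the functions $h_{Y_1},\dots,h_{Y_r}$ therefore solve one analytic differential equation with parameters $(\omega,\varepsilon)$. By (C1) and (C4), the initial values converge. This proves the first assertion.

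It follows that the recentered fields $\Phi_t^*F_j$ form an analytic family. By Noetherianity again, their $N$-th time derivative is, for some $N$, a combination of the lower ones with analytic coefficients. Solve this linear differential equation in $t$ and pull back by $\Psi_i$ to obtain (4). ∎

### Adapted coordinates

We use the following form of the Nagel–Stein–Wainger theorem, due to Street [St, Theorem 4.1].

> Let $Z_1,\dots,Z_r$ be smooth vector fields spanning $\mathbb R^n$, whose unit control ball about $o$ is relatively compact in their domain. Suppose $[Z_i,Z_j]=\sum c_{ij}^lZ_l$. There is an embedding $\Xi$ of the Euclidean unit ball, with $\Xi(0)=o$, such that the fields $\Xi^*Z_i$ are bounded in $C^\infty$ and span uniformly, and the Jacobian of $\Xi$ is comparable to a constant. The bounds depend only on $n$, $r$ and upper bounds for the derivatives of the $Z_i$ and $c_{ij}^l$.

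Consider a family of systems on a fixed coordinate ball about $o$. Assume it is bounded in $C^\infty$, satisfies (4) uniformly, and has uniformly bracket-generating time derivatives at $0$. For $0<\tau\le1$, let $d_\tau$ be the control distance of the fields
$$Y_{jm}=\tau^m\partial_t^mX_j(0),\qquad m<N.$$
Let $B_\tau(\rho)$ be its closed ball about $o$.

**Lemma 5.** (a) For small $\rho\le\tau^{1/4}$, there is a chart $\Xi$ as above in which the fields $\rho Y_{jm}$ are bounded in $C^\infty$ and uniformly bracket generating. Also $\Xi-o=O(\rho)$ in $C^\infty$, and
$$B_\tau(c\rho)\subset\Xi(\{|z|<1/2\})\subset B_\tau(C\rho).$$
All constants are uniform. In particular, the volumes of small balls are doubling.

(b) Let $\tau_i\equiv1$ or $\tau_i\to0$, and let $\rho_i\tau_i^{-1/4}\to0$. Rescale a sequence of these systems by $(\tau_i,\rho_i)$. After pullback by suitable embeddings $\Xi_i=o+O(\rho_i)$, a subsequence converges smoothly on a pointed manifold, with these properties:

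- each $B_{\tau_i}(R\rho_i)$ pulls back into a fixed compact set, and each compact set lies in these pullbacks for some $R$;
- Lebesgue measure divided by $|B_{\tau_i}(\rho_i)|$ pulls back to densities locally bounded above and below;
- the limits $\bar Y_{jm}$ of $\rho_iY_{jm}$ generate a transitive nilpotent Lie algebra of complete vector fields.

If $\tau_i\to0$, convergence holds on every bounded time interval, and the limit has $\beta=0$ and $X_j(t)=\sum_{m<N}t^m\bar Y_{jm}/m!$.

*Proof.* Suppose that brackets of length at most $r$ span uniformly when $\tau=1$. Since $\tau\ge\rho^4$, brackets of the $\rho Y_{jm}$ of length at most $r$ generate, with bounded smooth coefficients, every field of size $\rho^\ell$, where $\ell=(4N+1)r$. Each bracket of length greater than $\ell$ is therefore a combination of them with coefficients $O(\rho)$.

Apply Street's theorem to the brackets $Z_i$ of length at most $\ell$. The estimate on $\Xi-o$ follows from $d\Xi(\Xi^*Z_i)=Z_i\circ\Xi$. The inclusions and doubling follow from Chow's theorem in the chart, whose estimates are uniform on $C^\infty$-compact families.

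For (b), use these charts at radii $R_l\rho_i$, with $R_l$ increasing so fast that each half-ball chart lies inside the next. The transition maps and their inverses are bounded in $C^\infty$, because they match uniformly spanning families of fields. A diagonal subsequence gives an increasing union of limit charts.

In the limit, brackets longer than $\ell$ vanish and control balls are relatively compact. The generators are therefore complete, and Palais' theorem integrates their Lie algebra to a transitive group action. Finally, (4) gives convergence of the time-dependent fields, and $\beta(t,o)=0$ makes the rescaled $\beta$ of size $O(\tau_i)$. ∎

### The maximal configuration

A configuration has *$k$ linear coordinates* if there is a smooth map $\pi:U\to\mathbb R^k$ such that, for the limit system,
$$X_j(t)\pi=f_j(t)\ \text{ is independent of the point, and the vectors }f_j^{(m)}(0)\text{ span }\mathbb R^k.\tag{5}$$
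Necessarily $k\le n$. Also define
$$\operatorname{rk}(x,p)=\dim\operatorname{span}\{\partial_t^mX_j^{x,p}(0,x):\ m\ge0,\ j=1,2\}.$$

**Lemma 6.** Assume (C1)–(C4), and let $(x,p)$ be touching for $\phi$. Suppose that either (C5) holds, or $a_i=0$ and $w^{x,p}(0)\ne0$. Then some configuration has $\operatorname{rk}(x,p)$ linear coordinates.

*Proof.* Recenter at $(x_i,p)$, where $x_i$ is a recovery sequence. On a fixed neighborhood of $x$, the new functions are at least $-C|z-x_i|^2-o(1)$.

Rescale by $(1,\rho_i)$ and apply Lemma 5. If $\rho_i\to0$ slowly enough, (C2) and (C3) hold. Lemma 4 gives (C4). The new $a_i$ is $(a_i+w_i^{x_i,p})/\rho_i$, so (C5) holds on a short time interval.

Let $\Pi$ be a linear projection onto the span defining $\operatorname{rk}(x,p)$. The maps $\Pi(\Xi_i-x_i)/\rho_i$ converge smoothly. Their derivatives along the rescaled fields converge to $\Pi X_j^{x,p}(t,x)$, which gives (5). ∎

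**From now on, suppose that the points of $O$ that are not good have positive measure.** We show that a configuration exists.

The function $\mathcal V$ is locally $d$-Lipschitz, and the density theorem holds for $d$-balls. On the closed set $\Sigma=\{x\in K:\mathcal V(x)=g(x)\}$ we have $|\mathcal V(x)-\mathcal V(x')|\le d^2(x,x')/2$. So at a density point $x$ of $\Sigma$, we have $\mathcal V-\mathcal V(x)=o(d(x,\cdot))$. But a minimizer of speed $L$ ending at $x$ satisfies
$$\mathcal V(\gamma(-t))\le\mathcal V(x)-L^2t+L^2t^2/2.$$
Hence $L=0$, and $x$ is good.

We may therefore choose a density point $x_0\notin\Sigma$ of the set of points that are not good. Minimizers ending near $x_0$ have speed bounded below. Take the view at $x_0$ with $b=0$ and $T=\varepsilon=1$, and rescale it by $(\rho_i,\rho_i)$, where $\rho_i\to0$. Lemma 5 gives (C1)–(C4).

This rescaling preserves the magnitude of controls. By Lemma 3, at any touching pair the normal control is bounded away from zero. Lemma 6 now gives a configuration.

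Let **$k$ be the largest number of linear coordinates of any configuration**. By Lemma 6,
$$\operatorname{rk}(x,p)\le k\quad\text{for every touching pair of every configuration.}\tag{6}$$

## 4. A Liouville theorem

**Lemma 7.** Let $Y(t)$ be a polynomial curve in a finite-dimensional symplectic space $(E,\Omega)$. Suppose that the solutions of
$$\dot A=\Omega(A,Y)\,Y\tag{7}$$
starting in some Lagrangian subspace are polynomials. Then $\Omega(Y(s),Y(t))=0$ for all $s,t$.

*Proof.* The solutions of (7) are entire, and its flow preserves $\Omega$. Let $A_1,\dots,A_r$ be polynomial solutions forming a basis of a Lagrangian subspace.

For any solution $A$, the products $\Omega(A_i,A)$ are constant. Choose a rational curve $A_0$ with the same products, and write $A=A_0+\sum\alpha_iA_i$. The functions $\alpha_i$ are meromorphic on $\mathbb C$, and (7) shows that their derivatives are rational. Hence they are rational. So $A$ is rational and entire, and thus polynomial. The fundamental matrix of (7) is therefore polynomial, with determinant one.

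Define
$$\mathcal K\xi(t)=\int_0^t\Omega(Y(s),Y(t))\,\xi(s)\,ds .$$
The solution of $\xi=f+\mathcal K\xi$ is $f+\Omega(A,Y)$, where $\dot A=(f+\Omega(A,Y))Y$ and $A(0)=0$. By variation of constants, $(1-\mathcal K)^{-1}$ maps polynomials to polynomials.

Fix $m>\deg Y$, and let $\mathcal P_m$ be the space of polynomials of degree less than $m$. Then $\partial_t^m(1-\mathcal K)$ is a monic differential operator of order $m$ with polynomial coefficients. Its kernel $(1-\mathcal K)^{-1}\mathcal P_m$ consists of polynomials. Their Wronskian has no complex zero, so it is constant.

A basis with distinct degrees $d_1,\dots,d_m$ has Wronskian of degree $\sum d_i-\binom m2$. Hence the kernel is $\mathcal P_m$, and $\mathcal K$ preserves $\mathcal P_m$. Since $\mathcal K(t^{m-1})=O(t^m)$ at zero, it follows that $\mathcal K(t^{m-1})=0$. This holds for every large $m$, so the Weierstrass approximation theorem gives the claim. ∎

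**Proposition 8.** Consider a system with $\beta=0$ and with $X_1,X_2$ polynomial in $t$. Suppose their coefficients generate a transitive nilpotent Lie algebra $\mathfrak g$ of complete vector fields, and that $X_1$ is constant and central. Let $D$ be the control distance from $o$ defined by these coefficients.

Let $\phi$ be finite and lower semicontinuous. Suppose that at every touching pair, $w^{x,p}$ is a polynomial of degree less than $N$ whose coefficients are bounded by $C(1+D(x))$. Then $\phi$ is invariant under the flows of $[\mathfrak g,\mathfrak g]$.

*Proof.* To $(x,p)$ associate $q\in\mathfrak g^*$ by $q(A)=p(A(x))$. The normal control and the recentered fields depend only on $q$. Indeed,
$$w_j^q=q(X_j^q),\qquad X_j^q(t)=R_tX_j(t),\qquad\dot R_t=R_t\operatorname{ad}(w^q\cdot X),\quad R_0=I .$$

*Step 1. At every touching pair,*
$$q\big([X_2^q(s),X_2^q(t)]\big)=0.\tag{8}$$

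Work in coordinates near a touching pair $(x,p)$. For large $\Lambda$, let $z(\eta)$ maximize
$$\eta\cdot z-\phi(z)-\tfrac\Lambda2|z-x|^2$$
on a small closed ball about $x$. For $\eta$ near $p$, the pairs $(z(\eta),\ \eta-\Lambda(z(\eta)-x))$ are touching. They tend to $(x,p)$ as $\eta\to p$.

The point $z(\eta)$ is a subgradient of the maximum, which is convex in $\eta$. By Alexandrov's theorem, $z(\cdot)$ has a symmetric derivative $Q$ at almost every $\eta$. There the map from $\eta$ to the pair has derivative $(Q,I-\Lambda Q)$, whose image is a Lagrangian plane. By continuity, it suffices to prove (8) at such a pair.

Let $W\subset\mathfrak g^*$ be the image of this plane under the differential of $(x,p)\mapsto q$. Put $\Omega=q([\cdot,\cdot])$. If $A,B\in W^\perp$, the Hamiltonian vector fields of $p(A)$ and $p(B)$ lie in the plane, so $\Omega(A,B)=0$. Consequently the image of
$$\{A:\Omega(A,\cdot)\in W\}=\{A:\Omega(A,W^\perp)=0\}$$
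in $E=\mathfrak g/\ker\Omega$ contains a Lagrangian subspace.

The derivative $\xi$ of $w^q$ in a direction $\zeta\in W$ is a limit of difference quotients of polynomials of degree less than $N$. So it is a polynomial. Linearizing the equations for $w^q$ gives
$$\xi_j(t)=\zeta(X_j^q(t))+\Omega\Big(\int_0^t\xi\cdot X^q,\ X_j^q(t)\Big).$$
The curve $Y=X_2^q$ is polynomial, because $w^q$ is polynomial and $\mathfrak g$ is nilpotent. Also $X_1^q=X_1\in\ker\Omega$. If $\zeta=\Omega(A_0,\cdot)\in W$, then $A_0+\int_0^t\xi_2Y$ is thus a polynomial solution of (7) in $E$. Lemma 7 gives (8).

*Step 2. Invariance passes to brackets.* Define the subspaces
$$\mathfrak n=\{B\in[\mathfrak g,\mathfrak g]:q(B)=0\text{ at all touching pairs}\},$$
$$\mathfrak w=\{A\in\mathfrak g:|q(A)|\le C_A(1+D(x))\text{ at all touching pairs, for some }C_A\}.$$
Clearly $\mathfrak n\subset\mathfrak w$.

A finite lower semicontinuous function whose proximal subgradients all annihilate a coordinate direction is constant in that direction. This follows from the mean value inequality [CLSW, Chapter 3]. Straightening $B$ where it does not vanish, we see that $\phi$ is invariant under the flow of each $B\in\mathfrak n$.

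That flow therefore carries touching pairs to touching pairs, and it replaces $q$ by $q\circ e^{s\operatorname{ad}B}$. Since $B\in[\mathfrak g,\mathfrak g]$, the function $D$ is $O(|s|^{1/2})$ along an orbit as $|s|\to\infty$. This follows by lifting to a free nilpotent group and using its dilations.

For $A\in\mathfrak w$, the polynomial $s\mapsto q(e^{s\operatorname{ad}B}A)$ is thus $O(|s|^{1/2})$, so it is constant. We have proved
$$[\mathfrak n,\mathfrak w]\subset\mathfrak n.\tag{9}$$

*Step 3. Induction on time derivatives.* Put $Y_m=\partial_t^mX_2(0)$. Suppose that $Y_0,\dots,Y_{m-1}\in\mathfrak w$, and that all their brackets of length at least two lie in $\mathfrak n$. This is vacuous for $m=0$.

By (3), $\partial_t^lX_2^q(0)\in Y_l+\mathfrak n$ for $l\le m$. Hence $q(Y_m)=\partial_t^mw_2^q(0)$ at touching pairs, so $Y_m\in\mathfrak w$. Differentiating (8) and using (9) gives $[Y_l,Y_m]\in\mathfrak n$ for $l<m$. By (9), all longer brackets lie in $\mathfrak n$ too.

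This completes the induction. Since $X_1$ is central, $\mathfrak n=[\mathfrak g,\mathfrak g]$. ∎

## 5. Proof of Theorem C

Take a configuration with $k$ linear coordinates, and let $\pi,f_j$ be as in (5).

### Step 1. Normalization

By Lemma 3(a), the supports at $o$ on a short interval have bounded actions, and we may assume that their initial points converge. Take a regular trajectory from the limit point. By Lemma 2 and the support inequality, the $\phi_i$ are uniformly bounded above near its final point.

In that neighborhood $\phi$ has a touching pair $(x,p)$. Recenter at $(x_i,p)$, where $x_i$ is a recovery sequence, and translate $x_i$ to the origin. By Lemma 4 we again have a configuration. The flow of $w\cdot X$ only translates the values of $\pi$, so recentering preserves (5) with the same $f_j$.

We may thus assume that $U$ is a Euclidean ball about $o=0$ on which
$$|\phi_i|\le C,\qquad\phi(0)=0,\qquad\phi(z)\ge-C|z|^2.\tag{10}$$
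Shrink $U$ and $\sigma$ so that Lemma 4 applies at $(0,0)$.

### Step 2. Contact points

Fix a small $\delta>0$. For $y$ near $0$, let $m_i(y)$ be the minimum of $\phi_i(x)+\mathcal A_i$ over trajectories on $[0,\sigma]$ that end at $y$ and whose control satisfies $\|u\|_{L^1}\le\delta$. Here $x$ is the initial point.

These trajectories stay in a compact subset of $U$, and the minimum exists by the direct method. Choose a minimizer $(x,u)$, and a support at $x$ with control $v$. The minimizer is a continuation at $x$ among competitors satisfying the $L^1$ constraint.

Suppose $y_i\to0$ and $\limsup m_i(y_i)\le0$. A weak limit of the minimizers ends at $0$, so it satisfies $|z(t)|\le C\sqrt\sigma\|u\|_{L^2}$. By (10) and $\beta(t,0)=0$,
$$0\ge\phi(x)+\mathcal A\ge(\tfrac12-C\sigma)\|u\|_{L^2}^2 .$$
For small $\sigma$ the limit is therefore the constant trajectory. It follows that $x_i\to0$, $\phi_i(x_i)\to0$ and $u_i\to0$ strongly. By Lemma 3, $v_i\to w^{0,0}=0$.

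By Lemma 2, there are balls arbitrarily near $0$ on which $m_i$ is below any given positive number for all large $i$. Hence for every $\eta>0$ there is a ball $U'$ such that
$$|x|+\|u\|_{L^2(0,\sigma)}+\|v\|_{L^2(-\sigma,0)}\le\eta\qquad\text{for all }y\in U'\text{ and all large }i.\tag{11}$$

### Step 3. A reference geodesic at each contact point

Fix a small $\tau>0$. For $\zeta\in(\mathbb R^k)^*$, write $w_i^{x,\zeta}$ for the normal control with covector $\zeta\circ d\pi(0)$ at $x$. Put
$$\mathcal M_i(x,\zeta)=\int_{-\tau}^0\sum_jf_j(t)\,(w_i^{x,\zeta})_j(t)\,dt\in\mathbb R^k .$$

In the limit system, the derivative of the normal control at $(0,0)$ in the direction $\zeta$ solves $\xi=\zeta f+\mathcal K\xi$. Here $\mathcal K$ is a Volterra operator with bounded kernel, so its norm on $L^2(-\tau,0)$ is $O(\tau)$. Thus
$$\langle\zeta f,\xi\rangle\ge\tfrac12\|\zeta f\|^2>0\qquad\text{for }\zeta\ne0.$$
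So $\mathcal M_i(x,\cdot)$ is uniformly bi-Lipschitz on a small ball about $0$, for $x$ small and $i$ large.

Choose $\eta\le\tau$ small enough in (11). For each $y\in U'$ there is then a $\zeta$ in this ball, with $|\zeta|\le\tau$, such that $w^y:=w_i^{x,\zeta}$ satisfies
$$\int_{-\tau}^0\sum_jf_j\,(v-w^y)_j\,dt=0.\tag{12}$$

Recenter the $i$-th view at this covector. Denote its fields, its function and the recentering flow by $X^y,\phi^y,P_t^y$. Denote the distance $d_\tau$ and its balls about $x$ by $d^y$ and $B^y(s)$. Define the stopping radius
$$\rho(y)=\inf\big\{\rho>0:\ |\phi^y|\le s^2/\tau\text{ on }B^y(s)\text{ for all }s\in[\rho,\tau^{1/4}]\big\}.$$
By (10), $\rho(y)\le C\sqrt\tau$, with $C$ independent of $\tau$.

The recentered $\beta$ is bounded by $C|z-x|\le Cd^y(x,z)$. Together with (4), this shows that Lemma 1 applies with $D=d^y(x,\cdot)$ and any positive $\rho\ge\rho(y)$. For continuations, its proof only replaces an initial part of a control $u$ by $w^y$. When $\tau$ is small, this respects the $L^1$ constraint.

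### Step 4. If $\rho(y)=0$, then $x\in\mathcal G_i$

The central curve of the recentered view is a normal geodesic. By completeness it extends to the original time interval $[-1,0]$. Let $[t_0,0]$ be any subinterval on which it stays in $O$. The view extends to the corresponding time interval on a neighborhood of $x$, still with $\beta(t,x)=0$.

Near each time, Noetherianity gives a linear differential equation in $t$ for $X_j^y$, as in Lemma 4. Cover the interval by finitely many such neighborhoods. It follows that, near $x$, the field $X_j^y(t)$ is a combination of finitely many $\partial_t^mX_j^y(0)$ with bounded coefficients. By (4), those with $m<N$ suffice.

Lemma 1 therefore applies on this whole interval, with $\rho$ arbitrarily small. So every minimizer ending at $\Psi_i(x)$ agrees with the central geodesic on $[t_0,0]$. A minimizer contained in $O$ must then agree with it on all of $[-1,0]$. Hence $\Psi_i(x)$ is good.

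### Step 5. A stopping ball with few good points

Put $R=\tau^{-1/8}$. We claim that, along a subsequence of indices $i$, there are $y_i\in U'$ with $\rho(y_i)>0$ and
$$\frac{|\mathcal G_i\cap B^{y_i}(R\rho(y_i))|}{|B^{y_i}(\rho(y_i))|}\longrightarrow0.\tag{13}$$
In this step, constants may depend on $\tau$ but not on $i$ or $y$.

If $\sup_y\rho(y)$ does not tend to zero, (13) follows at once from (C3). So assume that it tends to zero.

Choose open sets $\mathcal O_i$, with $|\mathcal O_i|\to0$, that contain the good points of a fixed compact neighborhood of all our balls. If $\rho(y)>0$, put $s(y)=R\rho(y)$. If $\rho(y)=0$, use Step 4 to choose $0<s(y)<1/i$ with $B^y(s(y))\subset\mathcal O_i$. Write $Q_y=B^y(s(y))$.

We first prove that
$$Q_y\cap Q_{y'}\ne\emptyset\ \text{ and }\ s(y')\le2s(y)\quad\Longrightarrow\quad y'\in P_\sigma^y\big(B^y(Cs(y))\big).\tag{14}$$
Put $s=s(y)$, and let $x,x'$ be the two contact points. Clearly $|x-x'|\le Cs$. Take a support at a common point of the two balls and apply Lemma 1 to it in both views. This gives
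$$\|w^y-w^{y'}\|_{L^2(-\tau,0)}\le Cs.$$
The bi-Lipschitz property of $\mathcal M_i$ yields $|\zeta-\zeta'|\le Cs$. Therefore $w^{y'}-w^y=O(s)$ in $C^\infty$.

Use the chart of Lemma 5(a) for $X^y$ at radius $\Lambda s$, where $\Lambda\ge1$. In this chart $\Lambda sX^y$ is bounded in $C^\infty$, independently of $\Lambda$. As in (3),
$$\partial_t^mX_j^{y'}(0)=\big(\partial_t+\operatorname{ad}((w^{y'}-w^y)\cdot X^y)\big)^mX_j^y\big|_{t=0}.$$
So the fields defining $d^{y'}$, multiplied by $\Lambda s$, are bounded in this chart as well. Hence $Q_y\cup Q_{y'}$ lies within Euclidean distance $C/\Lambda$ of the origin of the chart. Fixing $\Lambda$ large gives $d^y(x,x')\le Cs$.

Now apply Lemma 1, in the view attached to $y$, to the continuation from $x'$ to $y'$. This proves (14).

By the Vitali selection procedure, there is a countable disjoint family of sets $Q_y$ such that every $Q_{y'}$ meets a selected $Q_y$ with $s(y')\le2s(y)$. The maps $P_\sigma^y$ have bounded Jacobians. So (14) and doubling give
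$$|U'|\le C\sum_{\rm selected}|Q_y|,\qquad\text{whereas}\qquad\sum_{\rm selected}|Q_y\cap\mathcal O_i|\le|\mathcal O_i|\to0 .$$
Some selected set therefore satisfies $|Q_y\cap\mathcal O_i|=o(|Q_y|)$. It is not contained in $\mathcal O_i$, so $\rho(y)>0$. Doubling now gives (13).

### Step 6. The limit at the stopping scale

Let $\tau_l\to0$. For each $l$, choose $i=i(l)$ very large and $y$ such that the ratio in (13) is at most $1/l$. Rescale the recentered view by $(\tau_l,\rho_l)$, where $\rho_l=\rho(y)\le C\sqrt{\tau_l}$, and apply Lemma 5(b).

Write $\tilde\phi_l$ for the resulting functions, and put $D_l=d^y(x,\cdot)/\rho_l$. The definition of the stopping radius gives
$$|\tilde\phi_l|\le(1+D_l)^2\ \text{ on }\{D_l\le c\tau_l^{-1/4}\},\qquad\sup_{\{D_l\le1\}}|\tilde\phi_l|\ge1.\tag{15}$$

This sequence is a configuration. Conditions (C1)–(C4) follow respectively from Lemma 5, (15), (13) and Lemma 4. The new function $a$ is $(\tau_l/\rho_l)(a_i+w^y)(\tau_lt)$. If $i(l)$ grows fast enough, it satisfies $|a|\to\infty$ and $|\dot a|\le C\tau_l|a|$, which gives (C5).

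Denote the limit by $\bar X,\bar\phi$. We check the hypotheses of Proposition 8.

*The fields.* By Lemma 5, $\beta=0$, the fields are polynomial in $t$, and their coefficients generate a nilpotent algebra $\mathfrak g$ as required. The direction of $a$ converges to a constant, which we take to be $(1,0)$ after rotating the controls. Then (2) gives $\partial_t\bar X_1=0$ and $[\bar X_1,\bar X_2(t)]=0$. So $\bar X_1$ is constant and central.

*Growth.* Smooth convergence and Chow's theorem give $\limsup D_l(z_l)\le D(z)$ whenever $z_l\to z$. Hence $|\bar\phi|\le(1+D)^2$. By (4) and (15), Lemma 1 applies to the rescaled views uniformly on every interval $[-H,H]$. By Lemma 3(b), every point $z$ has a support on every $[-H,0]$. For $H=1$, its control has norm at most $C(1+D(z))$.

*Linear coordinates.* Choose invertible matrices $L_l$ such that
$$\int_{-1}^0\sum_j\big(L_lf_j(\tau_lt)\big)\big(L_lf_j(\tau_lt)\big)^{\mathsf T}dt=I.$$
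By (4), $f_j(\tau t)=\sum_{m<N}(t^m/m!+O(\tau))\,\tau^mf_j^{(m)}(0)$. So $L_lf_j(\tau_lt)$ converges to a polynomial $\bar f_j$ of degree less than $N$, with the same normalization.

As $i\to\infty$, we have $X_j^y(t)\pi\to f_j(t)$ smoothly and uniformly in $y$. Take $i(l)$ so large that this error, multiplied by $\|L_l\|$, tends to zero. Then the maps $L_l(\pi\circ\Xi_l-\pi(x))/\rho_l$ converge to a map $\bar\pi$ with $\bar X_j\bar\pi=\bar f_j$.

*Polynomial controls.* Let $(z,p)$ be touching for $\bar\phi$. By (6) and analyticity in $t$, the vectors $\bar X_j^{z,p}(t,z)$ span a space of dimension at most $k$. The map $d\bar\pi$ sends them to the vectors $\bar f_j(t)$, which span $\mathbb R^k$. It is therefore injective on their span, and $p$ factors through it there. Hence
$$w_j^{z,p}(t)=\zeta\bar f_j(t)\quad\text{for some }\zeta\in(\mathbb R^k)^*.\tag{16}$$
This polynomial is the control of the support at $z$, so its coefficients are $O(1+D(z))$.

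Proposition 8 now shows that $\bar\phi$ is invariant under $[\mathfrak g,\mathfrak g]$.

### Step 7. The contradiction

Lift $\bar\phi$, through the orbit map at $o$, to the simply connected group with Lie algebra $\mathfrak g$. The lift descends to a locally bounded function $\psi$ on the vector space $V=\mathfrak g/[\mathfrak g,\mathfrak g]$. Since $\tilde\phi_l(o)=0$, we have $\psi(0)\le0$.

A control $\xi$ translates $V$ by $\int\xi\cdot\bar X$. The polynomial curves $\bar X_j$ span $V$, so their Gram matrices on $[-H,0]$ and $[0,H]$ tend to infinity with $H$. Thus each $h\in V$ is produced, on either interval, by a control $\xi_H$ with $\|\xi_H\|_{L^2}\to0$.

Compare a support having control $v$ with the controls $v\pm\xi_H$. This gives
$$\psi(z+h)+\psi(z-h)-2\psi(z)\le\|\xi_H\|^2\to0 .$$
So $\psi$ is concave, and in particular continuous.

By Lemma 1, the rescaled continuations at $o$ converge weakly on $[0,H]$ to a control $\bar u$. Bounded changes of a rescaled control have $L^1$ norm $O(\rho_l)$ before rescaling, so they are admissible.

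Suppose the trajectory with control $\bar u+\xi$ and the same final point is regular. By Lemma 2, it is a limit of competitors whose initial points form a recovery sequence. Hence
$$\psi\Big(-\int_0^H\xi\cdot\bar X\Big)\ge-\langle\bar u,\xi\rangle-\tfrac12\|\xi\|^2 .$$
Any control can be made regular by changing it on a short final interval. By continuity, this inequality therefore holds for all $\xi$.

Taking $\xi=0$ gives $\psi(0)=0$. Taking $\xi=\pm\xi_H$ and letting $H\to\infty$ gives $\psi(h)+\psi(-h)\ge0$. A concave function with these two properties is linear.

In particular $\bar\phi$ is smooth, and the constant sequence $o$ is a recovery sequence. By Lemma 3, the chosen supports at $o$ converge to the normal control $w_j(t)=\psi(\bar X_j(t))$. By (12),
$$\int_{-1}^0\sum_j\bar f_jw_j\,dt=0.$$
Together with (16), this forces $w=0$. Hence $\psi=0$ and $\bar\phi\equiv0$.

Finally, $\tilde\phi_l\to0$ locally uniformly. Let $z_l\to z$. The bound $\liminf\tilde\phi_l(z_l)\ge0$ is part of $\Gamma$-convergence. For the opposite bound, take a regular trajectory on $[-1,0]$ with small control $\xi$, from some point $z'$ to $z$. The supports at a recovery sequence for $z'$ converge strongly to the constant trajectory, because $(z',0)$ is touching. Join their initial points to $z_l$ by Lemma 2. The support inequality gives
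$$\limsup\tilde\phi_l(z_l)\le\tfrac12\|\xi\|^2,$$
which is arbitrarily small.

The sets $\{D_l\le1\}$ lie in a fixed compact set, so this contradicts the second inequality in (15). Almost every point of $O$ is therefore good, and Theorem C is proved. ∎

## 6. Scope

Analyticity is needed for the finiteness statements in Lemma 4 and Step 4. Rank two is essential in (2), which leaves one noncentral control in the limit, and in Lemma 7, which treats one control.

The analogue of Lemma 7 for two controls is false. For every $c$, all extremals of $\frac12(\dot x_1+cx_2)^2+\frac12\dot x_2^2$ are polynomials of degree at most three. The argument therefore does not settle higher rank, nor smooth non-analytic structures.
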